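\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\bigskip\noindent{\bf Step #1.}\par\medskip}

\title{On particles on the line which scatter without diffraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{`Two's company, three's a crowd.'}

\begin{abstract}
We consider equal masses on the line with a repulsive, short range potential, convex at large distances, which acts either between nearest neighbors or between all pairs. As Moser observed, the incoming momenta and the outgoing momenta each furnish a family of integrals for a scattering system. We determine the potentials for which the two families coincide, that is, for which the scattering is non-diffractive. Up to scaling, they are the Toda potential in the first case, and $1/x^2$ and $1/\sinh^2x$ in the second. It is enough to test three particles released from rest. For every other potential we deduce that particle number, momentum and energy span the additive integrals, and that three particles have no additional integral, polynomial of any degree in the momenta, whose coefficients converge as the particles separate. Long range potentials are not treated.
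\end{abstract}

\medbreak

In 1970, C.~Marchioro \cite{Mar} solved the scattering problem for three equal masses on the line which interact in pairs through the potential $\gamma/x^2$. He found that the particles go out with exactly the momenta with which they came in, in the opposite order. For two particles such an exchange is forced by the conservation of momentum and energy. For three particles these two laws only confine the outgoing momenta to a circle, and so the result reflects a special property of the potential.

To describe what followed, consider $N$ particles with Hamiltonian
\begin{equation}\label{ham}
H=\frac12\sum_{n=1}^Np_n^2+\sum_{n=1}^{N-1}V(q_{n+1}-q_n)+\eps\sum_{n\ge k+2}V(q_n-q_k),\qquad \eps\in\{0,1\}.
\end{equation}
We call the system a {\it chain} if $\eps=0$ and a {\it gas} if $\eps=1$. The differences $q_{n+1}-q_n$ are the {\it gaps}. They range over an interval $(\ell,\infty)$, where $-\infty\le\ell<\infty$ for a chain and $0\le\ell<\infty$ for a gas. We assume throughout that $V\in C^2(\ell,\infty)$ and that
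\begin{equation}\label{hyp}
\begin{gathered}
V'<0,\qquad V(\ell+)=\infty,\qquad V(\infty)=0,\\
V\ \hbox{is convex for large }x,\qquad \int^\infty V(x)\,dx<\infty .
\end{gathered}
\end{equation}
As $t\to\pm\infty$, all the gaps then tend to infinity and the momenta converge to limits $p^\pm=(p_1^\pm,\dots,p_N^\pm)$ (see Step 1). The scattering is called {\it non-diffractive} if, for every solution,
\begin{equation}\label{nd}
p_n^+=p^-_{N+1-n},\qquad 1\le n\le N .
\end{equation}

Three families of potentials are known to have this property. With $\gamma,\kappa>0$, they are
\begin{equation}\label{list}
\begin{array}{lll}
\hbox{for a chain:}& V(x)=\gamma e^{-\kappa x},&\ell=-\infty,\\[2pt]
\hbox{for a gas:}& V(x)=\gamma/x^{2}\quad\hbox{or}\quad V(x)=\gamma/\sinh^{2}\kappa x,&\ell=0 .
\end{array}
\end{equation}
The first is the potential of M.~Toda \cite{To}. For the Toda chain and for the inverse square gas, \eqref{nd} was proved for all $N$ by J.~Moser \cite{Mo1}, \cite{Mo2}, in the first case using the Lax pair of H.~Flaschka \cite{Fl}. The hyperbolic gas was treated by F.~Calogero, O.~Ragnisco and C.~Marchioro \cite{CRM}. The mechanism is the same in each case. Let $L$ be the Hermitian matrix with diagonal $p_1,\dots,p_N$, in which $L_{kn}=i\sqrt{V(q_n-q_k)}$ if $k<n$ is an interacting pair, and $L_{kn}=0$ for the other pairs. For the potentials \eqref{list} the spectrum of $L$ is constant along solutions. As $L$ becomes diagonal when the particles separate, $p^+$ and $p^-$ both list this spectrum, and \eqref{nd} follows.

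Property \eqref{nd} is the particle version of the elastic collision of solitons. It leads to the factorization of the scattering into two-body collisions (see P.~Kulish \cite{Ku} and S.~Ruijsenaars \cite{Ru}), and its quantum analog is the basis of the asymptotic Bethe ansatz (see B.~Sutherland \cite{Su}). The converse problem, to describe all the potentials with this property, goes back at least to N.~Khimchenko and Ya.~Sinai \cite{KS}, who speak of reflectionless potentials. We know of no complete solution.

There are, on the other hand, many classification theorems which start from an algebraic hypothesis. Potentials which admit an integral of degree three in the momenta were studied by S.~Pidkuiko and A.~Stepin \cite{PS}. The functional equations which arise from such integrals, and from Lax pairs of a prescribed form, were solved in \cite{BC}, \cite{BP} and \cite{BB}. Commuting differential operators with prescribed symbols are classified in \cite{OOS}, and chains with strictly local higher symmetries or conservation laws in \cite{Ya}. These results do not settle the scattering problem, because \eqref{nd} does not say that any integral is polynomial, or local.

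What \eqref{nd} does say is best seen from an observation of Moser \cite{MZ}, which was developed by P.~Deift, L.-C.~Li, H.~Spohn, C.~Tomei and T.~Trogdon \cite{DLSTT} in their analysis of the Toda chain with external forcing. Let $\Phi_t$ be the flow of $H$ and $\Phi^0_t$ the free flow. If the solutions approach free motion fast enough, the wave operators
\[
W^\pm=\lim_{t\to\pm\infty}\Phi^0_{-t}\circ\Phi_t
\]
exist, are symplectic, and satisfy $W^\pm\circ\Phi_t=\Phi_t^0\circ W^\pm$. They carry the integrals $p_n$ of the free flow to commuting integrals $p_n^\pm=p_n\circ W^\pm$ of $H$. Thus repulsive systems are integrable in great generality (see also \cite{Hu}, \cite{GZ}), and the mere existence of integrals cannot single out \eqref{list}. But the construction yields {\it two} families of integrals, one from the future and one from the past, and \eqref{nd} says that they are the same family.

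\medskip
In this paper we determine when this happens.

\medskip
\noindent{\bf Theorem 1.} {\it For a chain or a gas satisfying \eqref{hyp}, the following are equivalent.
\begin{itemize}
\item[(i)] The scattering is non-diffractive for every $N$.
\item[(ii)] The scattering is non-diffractive for $N=3$.
\item[(iii)] Whenever three particles are released from rest, the middle one ends up at rest: $p_2^+=0$.
\item[(iv)] $V$ is one of the potentials \eqref{list}.
\end{itemize}}

\medskip
No analyticity is assumed, and no asymptotic form is prescribed for $V$ at either end of its domain.

The question also matters in statistical mechanics, where the additive conserved quantities label the stationary states and are the fields in the hydrodynamic equations (see \cite{Sp}, and see \cite{GS}, \cite{Gu} for earlier work on additive integrals). One expects a dichotomy: either there are infinitely many such quantities, or there are only the classical ones. Say that a function $K$ on phase space {\it has the limit} $\Lambda$, where $\Lambda:\RR^N\to\RR$ is continuous, if $K(q,p)\to\Lambda(u)$ whenever all the gaps tend to infinity and $p\to u$. For example, a polynomial in the momenta whose coefficients converge as the gaps tend to infinity has a polynomial limit. By an {\it additive integral} we mean a sequence $K_N$, $N\ge1$, of integrals of the $N$ particle systems with limits $\varphi(p_1)+\dots+\varphi(p_N)$, for one continuous function $\varphi$. For the potentials \eqref{list} every $\varphi$ occurs, as one may take $K_N=\tr\varphi(L)$. For all other potentials we have the following.

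\medskip
\noindent{\bf Theorem 2.} {\it Suppose that $V$ satisfies \eqref{hyp} and is not one of the potentials \eqref{list}.
\begin{itemize}
\item[(a)] Every integral of the three particle system which has a real analytic limit is a function of $H$ and $p_1+p_2+p_3$.
\item[(b)] Every additive integral is a linear combination of $N$, $\sum p_n$ and $H$.
\end{itemize}}

\medskip
Some condition at infinity is needed here, since the $p_n^+$ are integrals for every $V$.

We take two ideas from \cite{DLSTT}. The first is to work with the integrals given by the wave operators. Only their momentum components are needed, and we construct these directly. The second is to compare the motion with a decoupled motion, in which an end particle has been detached. In \cite{DLSTT} the coupling dies out and is discarded. Here we keep its leading term, and show that \eqref{nd} forces this term to vanish.

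The proof has five steps. In Step 1 we construct $p^\pm$, and write the cubic integral $\sum(p_n^+)^3$ for three particles as a polynomial in the momenta plus an integral along the orbit. In Step 2 we describe the solutions released from rest when the third particle is far away: they consist of two binary collisions. In Step 3 we treat potentials which decay slowly, in the sense of a doubling condition. Here both collisions contribute, and we are led to $\gamma/x^2$. In Step 4 we treat all remaining potentials. An identity with a favorable sign shows that only the first collision contributes, and we are led to $\gamma e^{-\kappa x}$ and $\gamma/\sinh^2\kappa x$. In Step 5 we prove Theorem 2.

\step{1}

Write $f=-V'>0$, and let $U$ denote the potential energy in \eqref{ham}. For large $x$ the force $f$ is nonincreasing, a fact we use without comment. As $V$ is decreasing and integrable at infinity, and convex there,
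\begin{equation}\label{decay}
xV(x)\to0,\qquad xf(x)\le2V(x/2)\ \hbox{ for large }x,\qquad x^2f(x)\to0 .
\end{equation}

The existence of $p^\pm$ is standard (cf. \cite{Mo1}, \cite{Va}, \cite{Ga}). Conservation of $H$ bounds the momenta and keeps the gaps away from $\ell$, so solutions exist for all time. The sums $S_k=p_1+\dots+p_k$ satisfy
\[
\dot S_k\le-f(q_{k+1}-q_k)<0\quad(k<N),\qquad \dot S_N=0 .
\]
Hence $p(t)$ converges to a limit $p^+$ as $t\to\infty$, and $\int_0^\infty f(q_{k+1}-q_k)\,dt<\infty$. Each gap is a Lipschitz function of $t$, and so this integral would diverge if the gap returned to a bounded set at arbitrarily late times. Thus all the gaps tend to infinity, $U\to0$, and
\[
p_1^+\le\dots\le p_N^+,\qquad |p^+|^2=2H .
\]
The limit $t\to-\infty$ is obtained by time reversal, $p^-(q,p)=-p^+(q,-p)$.

Let $d_k=S_k(\infty)-S_k(0)\le0$. Summing by parts, and using $|p^+|^2-|p|^2=2U$, we find at $t=0$
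\begin{equation}\label{close}
\begin{aligned}
|p^+-p|^2&=2U+2\sum_{k<N}d_k(p_{k+1}-p_k)\\
&\le 2U+C_N\sqrt H\sum_{k<N}\max(p_k-p_{k+1},0).
\end{aligned}
\end{equation}
The last expression is a continuous function on phase space which tends to zero along every solution. Given a point and $\delta>0$, we can therefore choose $t$ so that $|p^+-p\circ\Phi_t|<\delta$ in a neighborhood of the point. It follows that $p^+$ is continuous. Note also that if an integral $K$ has the limit $\Lambda$, then
\begin{equation}\label{inter}
K=\Lambda(p^+)=\Lambda(p^-).
\end{equation}

In Theorem 1, the implication (iv) $\Rightarrow$ (i) is the classical result recalled above, and (i) $\Rightarrow$ (ii) is trivial. For a solution released from rest $p^-=-p^+$, and so (ii) $\Rightarrow$ (iii). It remains to prove that (iii) $\Rightarrow$ (iv).

From now on $N=3$. Set
\[
x=q_2-q_1,\quad y=q_3-q_2,\quad r=x+y,
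\]
\[
A=V(x)-\eps V(r),\qquad B=V(y)-\eps V(r).
\]
Both $A$ and $B$ are positive. Let $U_n$ be the sum of the potentials acting on the $n$th particle,
\[
U_1=V(x)+\eps V(r),\quad U_2=V(x)+V(y),\quad U_3=V(y)+\eps V(r),
\]
and consider
\[
I=\frac13\sum_{n=1}^3p_n^3+\sum_{n=1}^3p_nU_n .
\]
In $\dot I$, an interacting pair $k<n$ contributes $f(q_n-q_k)(p_n^2-p_k^2)$ through the first sum, and the opposite amount through $\sum p_n\dot U_n$. Thus $\dot I=\sum\dot p_nU_n$, which is
\begin{equation}\label{psi}
\dot I=\Psi(x,y)\equiv f(x)B-f(y)A-\eps f(r)\big(V(x)-V(y)\big).
\end{equation}
Note that $\Psi(y,x)=-\Psi(x,y)$. This computation is classical, and $\Psi\equiv0$ is the functional equation of \cite{BP}, \cite{BB} when $\eps=1$. For a general $V$ it gives Cook's formula for Moser's cubic integral,
\[
\frac13\sum_{n=1}^3(p_n^+)^3=I+\int_0^\infty\Psi\,dt .
\]
For a solution released from rest, $I=0$ at $t=0$ and $\sum p_n^+=0$, so that
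\begin{equation}\label{cook}
p_1^+p_2^+p_3^+=\int_0^\infty\Psi\,dt .
\end{equation}
Hence (iii) implies that
\begin{equation}\label{zero}
\int_0^\infty\Psi\,dt=0\quad\hbox{for every solution released from rest.}
\end{equation}

\step{2}

We begin with two particles. For $E>0$, put $a=\sqrt E$ and $\xi=V^{-1}(E)$, and let $X_E$ solve
\[
\ddot X=2f(X),\qquad X(0)=\xi,\quad\dot X(0)=0 .
\]
Then $X_E$ is even, $\dot X_E^2=4(E-V(X_E))$, and $\dot X_E\to2a$ as $t\to\infty$. If $w$ is measurable and locally bounded on $(\ell,\infty)$, and integrable at infinity, the integral
\[
\langle w\rangle(E)\equiv\int_0^\infty w(X_E(t))\,dt=\int_\xi^\infty\frac{w(x)\,dx}{2\sqrt{E-V(x)}}
\]
converges absolutely. Fubini's theorem gives Abel's inversion formula,
\begin{equation}\label{abel}
\int_0^E\frac{\langle w\rangle(E')}{\sqrt{E-E'}}\,dE'=\frac\pi2\int_{V^{-1}(E)}^\infty w(x)\,dx .
\end{equation}

By the {\it solution $(E,z)$} we mean the three particle solution, for $t\ge0$, which is released from rest at
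\[
x=\xi,\qquad y=z-\xi/2 .
\]
We fix $E$ and let $z\to\infty$. All the statements below hold for $z$ sufficiently large, depending on $E$, and $o(1)$ refers to this limit. The positive constants $c,C$ are absolute, while $c_E,C_E$ may depend on $E$ and $V$.

Put $P=-p_1$ and $Q=p_3$, so that $p_2=P-Q$. Then
\begin{equation}\label{eqs}
\dot x=2P-Q,\quad\dot y=2Q-P,\quad\dot P=f(x)+\eps f(r),\quad\dot Q=f(y)+\eps f(r),
\end{equation}
\begin{equation}\label{energy}
P^2-PQ+Q^2+V(x)+V(y)+\eps V(r)=H=E+o(1).
\end{equation}
Both $P$ and $Q$ increase from $0$, and by \eqref{energy} both are at most $2\sqrt{H/3}$. As $\dot y+\dot x/2=3Q/2$ and $\dot r=P+Q$, we have for all $t\ge0$
\begin{equation}\label{above}
y\ge z-x/2,\qquad\hbox{and for a gas also}\quad r\ge\max(z,x,y).
\end{equation}

On bounded intervals of time $f(y)$ and $\eps f(r)$ tend to zero. Hence the third particle decouples, and
\begin{equation}\label{first}
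(x,\;y-z,\;P,\;Q)\to(X_E,\;-X_E/2,\;\dot X_E/2,\;0)
\end{equation}
uniformly on such intervals. This is the first collision. Let
\[
\xi'=V^{-1}(E/10),
\]
and let $T_0$ be the first time at which $x=\xi'$. By \eqref{first}, $T_0$ has a finite limit and $P(T_0)\to\sqrt{0.9}\,a$. It follows that for $t\ge T_0$
\begin{equation}\label{speed}
0.94\,a\le P\le1.17\,a,\qquad0\le Q\le1.17\,a,\qquad0.7\,a\le\dot x\le2.4\,a .
\end{equation}
For $R\ge\xi'$ we write $T(R)$ for the time at which $x=R$, and we put $T_1=T(3z/2)$. Then $T_1\le C_Ez$. On $[0,T_1]$ we have $y\ge z/4$ by \eqref{above}, and so $Q\le C_Ezf(z/4)$. Integrating once more and using \eqref{decay}, we obtain
\begin{equation}\label{line}
Q=o(1),\qquad0\le y-(z-x/2)\le o(1),\qquad\hbox{uniformly on }[0,T_1].
\end{equation}

We now describe the second collision. If $\tau$ is large and fixed, then by \eqref{speed}
\[
0\le P(t)-P(\tau)\le2\int_\tau^\infty f(x)\,dt\le CV(x(\tau))/a,\qquad t\ge\tau .
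\]
Together with \eqref{first}, this shows that $P(t)\to a$ whenever $t$ and $z$ both tend to infinity. By \eqref{speed} and \eqref{line}, $\dot y<0$ on $[T_0,T_1]$. Since $y\to\infty$ as $t\to\infty$, there is a first time $t_z>T_1$ at which $\dot y=0$. At this time $P\to a$, $Q\to a/2$ and $x\ge3z/2$, so that $V(y(t_z))\to E/4$ by \eqref{energy}. As $\ddot y=2f(y)-f(x)+\eps f(r)$, we conclude that
\begin{equation}\label{second}
y(t_z+t)\to X_{E/4}(t),\qquad Q(t_z+t)\to\tfrac12\big(a+\dot X_{E/4}(t)\big),
\end{equation}
uniformly for bounded $t$. The last expression tends to $0$ as $t\to-\infty$ and to $a$ as $t\to\infty$. Now $Q$ is increasing, so for a suitable fixed $\tau$ we have $Q\le0.1\,a$ before the time $t_z-\tau$ and $Q\ge0.9\,a$ after the time $t_z+\tau$. Hence $\dot y\le-0.7\,a$ on $[T_0,t_z-\tau]$, and $\dot y\ge0.6\,a$ on $[t_z+\tau,\infty)$. With \eqref{speed} this gives
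\begin{equation}\label{linear}
x(t)\ge c_Et-C_E,\qquad y(t)\ge c_E|t-t_z|-C_E,\qquad t\ge0 .
\end{equation}
In particular $t_z\le C_Ez$. For every fixed $\tau$,
\[
0\le x(t_z)+2y(t_z)-2z=3\int_0^{t_z}Q\,dt\le C_EzQ(t_z-\tau)+C_E\tau .
\]
Dividing by $z$, and letting $z\to\infty$ and then $\tau\to\infty$, we find
\begin{equation}\label{where}
x(t_z)/z\to2 .
\end{equation}

Finally, set
\[
\chi(x)=(1+|x|)f(x)+2V(x).
\]
By \eqref{decay}, $\chi(x)\le CV(x/2)$ for large $x$. As $x$ and $y$ never fall below $V^{-1}(H)$, it follows from \eqref{linear} that
\begin{equation}\label{chi}
\int_0^\infty\big(\chi(x)+\chi(y)\big)\,dt\le C_E .
\end{equation}
Moreover, the part of this integral outside $[0,\tau]\cup[t_z-\tau,t_z+\tau]$ tends to zero as $\tau\to\infty$, uniformly for large $z$.

\step{3}

The size of the coupling to a distant particle is measured by the function
\[
h=V\quad\hbox{for a chain},\qquad h=f\quad\hbox{for a gas}.
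\]
In this step we assume \eqref{zero}, together with the doubling condition
\begin{equation}\label{doub}
\liminf_{y\to\infty}\frac{h(3y/2)}{h(y)}>0 .
\end{equation}
Then, for each fixed $\lambda>0$, the ratio $h(\lambda y)/h(y)$ is bounded above and below as $y\to\infty$.

Suppose that $x\le y$ and that $y$ is large. For a gas, $B\le xf(y)$ and $f(r)\le f(y)$. For a chain, \eqref{decay} and \eqref{doub} give $f(y)=o(V(y))$. In both cases \eqref{psi} yields $|\Psi|\le h(y)\chi(x)$, and there is a symmetric bound for $y\le x$. On the solution $(E,z)$ we have $\max(x,y)\ge2z/3$ by \eqref{above}, and so
\begin{equation}\label{dom}
|\Psi|\le C_Eh(z)\big(\chi(x)+\chi(y)\big).
\end{equation}

Let $z_j\to\infty$ be a sequence for which there is a number $\rho$ such that
\begin{equation}\label{good}
\frac{h(y_j)}{h(z_j)}\to1\ \hbox{ whenever }\ \frac{y_j}{z_j}\to1,\qquad
\frac{h(y_j)}{h(z_j)}\to\rho\ \hbox{ whenever }\ \frac{y_j}{z_j}\to2 .
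\end{equation}
Define
\[
w(x)=f(x)\quad\hbox{for a chain},\qquad w(x)=xf(x)-2V(x)\quad\hbox{for a gas}.
\]
On the solution $(E,z_j)$, it follows from \eqref{psi} and \eqref{first} that $\Psi/h(z_j)\to w(X_E(t))$ for bounded $t$. By \eqref{second}, \eqref{where} and the antisymmetry of $\Psi$, the same quotient at the time $t_{z_j}+t$ tends to $-\rho\,w(X_{E/4}(t))$. By \eqref{dom} and the remark after \eqref{chi}, the remaining times are negligible. Thus
\begin{equation}\label{two}
\lim_{j\to\infty}\frac1{h(z_j)}\int_0^\infty\Psi\,dt=\langle w\rangle(E)-2\rho\,\langle w\rangle(E/4).
\end{equation}
By \eqref{zero} the right side vanishes for every $E$. Applying \eqref{abel}, we find that
\begin{equation}\label{omega}
\Omega(E)=4\rho\,\Omega(E/4),\qquad\hbox{where}\quad\Omega(E)=\int_{V^{-1}(E)}^\infty w(x)\,dx .
\end{equation}

To find sequences satisfying \eqref{good}, we use the familiar device of P\'olya peaks. Let $\beta=1$ for a chain and $\beta=2$ for a gas. By \eqref{decay}, $y^\beta h(y)\to0$. Let $b_j$ be a point at which this function attains its maximum over $[j,\infty)$. By Helly's theorem we may pass to a subsequence along which
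\[
h(\lambda b_j)/h(b_j)\to\eta(\lambda)\qquad\hbox{for all }\lambda\ge1 .
\]
The limit is nonincreasing, and $0<\eta(\lambda)\le\lambda^{-\beta}$. Choose $\lambda_0>1$ so that $\eta$ is continuous at all the points $2^i\lambda_0$, $i\ge0$. For each $i$, the sequence $z_j=2^i\lambda_0b_j$ satisfies \eqref{good} with $\rho=\eta(2^{i+1}\lambda_0)/\eta(2^i\lambda_0)$. Iterating \eqref{omega}, we obtain
\begin{equation}\label{iter}
\eta(\lambda_0)\,\Omega(E)=4^i\,\eta(2^i\lambda_0)\,\Omega(4^{-i}E),\qquad i\ge0 .
\end{equation}

For a chain $\Omega(E)=E$, and \eqref{iter} says that $\eta(2^i\lambda_0)$ is independent of $i$, which is impossible. For a gas the right side of \eqref{iter} is at most $|\Omega(4^{-i}E)|$ in absolute value, and this tends to zero. Hence $\Omega\equiv0$, that is, $xV'+2V=0$. Thus $V=\gamma/x^2$, and $\ell=0$ since $V(\ell+)=\infty$. This proves (iv) under the condition \eqref{doub}.

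\medskip
\noindent{\bf Remark:} Formula \eqref{two} does not depend on \eqref{zero}, and with \eqref{cook} it measures the diffraction. Take $V=x^{-\alpha}$, $\alpha>1$. For the chain, $\langle w\rangle(E)=\sqrt E$ and $p_1^+p_3^+\to-E$, so that
\[
p_2^+=-\big(1-2^{-\alpha}+o(1)\big)\,z^{-\alpha}/\sqrt E .
\]
For the gas, the right side of \eqref{two} is a positive multiple of $(\alpha-2)(1-2^{2/\alpha-1-\alpha})$.

\step{4}

We continue to assume \eqref{zero}. Without \eqref{doub} we no longer have the bound \eqref{dom}, and the long flight between the two collisions could be more important than either of them. This does happen, for example, when $V$ has a Gaussian tail. We will show that the flight contributes with a definite sign, and use \eqref{zero} itself to control it.

Along any solution,
\begin{equation}\label{AB}
\frac d{dt}(AB)=-\dot xf(x)B-\dot yf(y)A+\eps\dot rf(r)(A+B).
\end{equation}
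Using also $\ddot x=2f(x)-f(y)+\eps f(r)$, we find on the solution $(E,z)$, for $t\ge T_0$,
\begin{equation}\label{key}
\begin{aligned}
\Psi+\frac d{dt}\Big(\frac{AB}{\dot x}\Big)={}&-\frac{\dot r\dot x-B}{\dot x^2}\,f(y)A-\frac{2f(x)AB}{\dot x^2}\\
&+\eps f(r)\Big(\frac{\dot r}{\dot x}(A+B)-V(x)+V(y)-\frac{AB}{\dot x^2}\Big).
\end{aligned}
\end{equation}
By \eqref{energy} and \eqref{speed},
\[
\dot r\dot x-B\ge(P+Q)(2P-Q)-H+P^2-PQ+Q^2=3P^2-H\ge a^2 .
\]
Thus the right side of \eqref{key} is at most $-cf(y)A+C\eps f(r)(V(x)+V(y))$.

For fixed $R\ge\xi'$, put
\[
M(R)=\int_{T(R)}^\infty f(y)A\,dt,\qquad Z(R)=\eps\int_{T(R)}^\infty f(r)\big(V(x)+V(y)\big)\,dt,
\]
\[
D(z,R)=V(z-R/2)-\eps V(z+R/2).
\]
For $t\le T(R)$ we have $x\le R$ and $y\ge z-R/2$. Hence, by the monotonicity and convexity of $V$,
\begin{equation}\label{BD}
B\le D(z,R)\qquad\hbox{on }[0,T(R)].
\end{equation}
In particular $AB\le V(R)D(z,R)$ at the time $T(R)$, while $AB\to0$ as $t\to\infty$. Integrating \eqref{key}, we obtain
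\begin{equation}\label{upper}
\int_{T(R)}^\infty\Psi\,dt\le\frac CaV(R)D(z,R)-cM(R)+CZ(R).
\end{equation}
Integrating \eqref{AB} gives a bound for $\int f(x)B\,dt$, and then \eqref{psi} gives
\begin{equation}\label{abs}
\int_{T(R)}^\infty|\Psi|\,dt\le\frac CaV(R)D(z,R)+CM(R)+CZ(R).
\end{equation}

To estimate $Z$, which is present only for a gas, recall that $r\ge z$ always, and that $r\ge3z/2$ after the time $T_1$. Also $\int_0^{T_1}V(y)\,dt\le C_EzV(z/4)=o(1)$. By \eqref{speed} and \eqref{chi},
\begin{equation}\label{Z}
Z(R)\le\eps f(z)\Big(\frac Ca\int_R^\infty V\,dx+o(1)\Big)+\eps C_Ef(3z/2).
\end{equation}

Now take $R=\xi'$, so that $T(R)=T_0$ and $a^2=10V(\xi')$. As $\Psi\le f(x)B+\eps f(r)V(y)$ and $f(x)\le\dot P$, it follows from \eqref{BD} that
\[
\int_0^{T_0}\Psi\,dt\le CaD(z,\xi')+\eps f(z)\,o(1).
\]
Adding this to \eqref{upper}, and using \eqref{zero} and \eqref{Z}, we arrive at the basic estimate
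\begin{equation}\label{basic}
aM(\xi')\le CV(\xi')D(z,\xi')+\eps f(z)\Big(C\int_{\xi'}^\infty V\,dx+o(1)\Big)+\eps C_Ef(3z/2).
\end{equation}
It is important that the constant $C$ here does not depend on $E$.

\medskip
As a first consequence, $V$ cannot decay faster than exponentially. Fix $E=1$ and put $y_*=z-\xi'/2$. The right side of \eqref{basic} is at most $C_Eh(y_*)$. On the other hand, while $\xi'+4\le x\le\xi'+6$ we have $y\le y_*-1$ by \eqref{line}, and $A\ge V(\xi'+6)/2$. Therefore $M(\xi')\ge c_Ef(y_*-1)$, and so $f(y_*-1)\le C_Eh(y_*)$. For a chain we also have $V(y_*-1)\le V(y_*)+f(y_*-1)$. Thus in both cases there is a constant $C_V$ such that
\begin{equation}\label{exp}
h(y-1)\le C_Vh(y),\qquad f(y)\le C_Vh(y),\qquad\hbox{for all large }y .
\end{equation}

\medskip
In view of Step 3 we may suppose that \eqref{doub} fails. Choose $z_j\to\infty$ with $h(3z_j/2)/h(z_j)\to0$. By \eqref{exp},
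\begin{equation}\label{far}
h(3z_j/2+s)=o(h(z_j))\qquad\hbox{for every }s\in\RR .
\end{equation}
By \eqref{exp} and Helly's theorem, we may also suppose that
\[
f(z_j+s)/h(z_j)\to g(s)\qquad\hbox{for every }s\in\RR,
\]
where $g$ is finite, nonnegative and nonincreasing. Put
\[
G(s)=1-\int_0^sg,\qquad\Delta_s(x)=G(s-x/2)-\eps G(s+x/2).
\]
By bounded convergence, $D(z_j+s,x)/h(z_j)\to\Delta_s(x)$. By \eqref{exp}, $G>0$ for a chain and $g>0$ for a gas, so that $\Delta_s>0$ on $(\ell,\infty)$. The function $\Delta_s$ is locally Lipschitz, and almost everywhere
\[
2\Delta_s'(x)=g(s-x/2)+\eps g(s+x/2).
\]
Define
\[
w_s(x)=f(x)\Delta_s(x)-V(x)\big(g(s-x/2)+\eps g(s+x/2)\big).
\]

Fix $E$ and $s$, and consider the solutions $(E,z)$ with $z=z_j+s$. The monotone function $g$ has at most countably many discontinuities. So by \eqref{first} and \eqref{psi},
\begin{equation}\label{loc}
\frac\Psi{h(z_j)}\to w_s(X_E(t)),\qquad\frac{f(y)A}{h(z_j)}\to g\big(s-X_E(t)/2\big)\,V(X_E(t))
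\end{equation}
for all but countably many $t$, and boundedly on bounded intervals. By \eqref{basic}, $M(\xi')/h(z_j)$ is bounded. Fatou's lemma then shows that $g(s-x/2)V(x)$ is integrable at infinity, and hence so is $V\Delta_s'$. For large $R_0$ and $R>R_0$,
\[
V(R)\Delta_s(R)\le V(R)\Delta_s(R_0)+\int_{R_0}^\infty V\Delta_s'\,dx .
\]
Letting $R\to\infty$ and then $R_0\to\infty$, we see that
\begin{equation}\label{VD}
V(R)\Delta_s(R)\to0\quad\hbox{as }R\to\infty,\qquad\hbox{for every }s .
\end{equation}
An integration by parts shows that $f\Delta_s$, and so also $w_s$, is integrable at infinity.

We must show that the part of $\int\Psi\,dt$ which lies beyond $x=R$ is negligible when $R$ is large. The point is that solutions of all energies fly along nearly the same line in the $(x,y)$ plane, so that \eqref{basic} for a slow solution controls the tail of a fast one. Fix $R>\xi'$, so large that $V$ is convex on $[R,\infty)$. Put $\tilde E=10V(R)$, and denote by a tilde the quantities attached to the solution $(\tilde E,z-1)$. Then $\tilde\xi'=R$. For $R\le x\le3(z-1)/2$ we may regard $y$ and $\tilde y$ as functions of $x$, and by \eqref{line}
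\[
\tilde y\le y\le\tilde y+2\le2\tilde y .
\]
Hence $f(y)\le f(\tilde y)$. Also $A\le2\tilde A$: for a chain $A=\tilde A$, and for a gas $V(x)-V(x+y)$ is an increasing concave function of $y$ which vanishes at $y=0$. Changing variables from $t$ to $x$ and back by means of \eqref{speed}, we see that this range of $x$ contributes at most $C\tilde a\tilde M(R)/a$ to $M(R)$.

For $x\ge3(z-1)/2$ we use $A=V(x)$ for a chain, and $A\le yf(x)$ for a gas. By \eqref{chi} and \eqref{far}, this range contributes at most $C_Eh(3(z-1)/2)=o(h(z_j))$. Applying \eqref{basic} to the solution $(\tilde E,z-1)$, we conclude that
\[
\limsup_{j\to\infty}\frac{M(R)}{h(z_j)}\le\frac Ca\Big(V(R)\Delta_{s-1}(R)+\eps g(s-1)\int_R^\infty V\,dx\Big).
\]
By \eqref{VD} the right side tends to zero as $R\to\infty$. It now follows from \eqref{abs}, \eqref{Z}, \eqref{far} and \eqref{VD} that
\[
\lim_{R\to\infty}\ \limsup_{j\to\infty}\ \frac1{h(z_j)}\int_{T(R)}^\infty|\Psi|\,dt=0 .
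\]
Together with \eqref{zero} and \eqref{loc}, this gives
\[
\langle w_s\rangle(E)=0\qquad\hbox{for all }E>0,\ s\in\RR .
\]

By \eqref{abel}, $w_s=0$ almost everywhere on $(\ell,\infty)$. But $(V\Delta_s^2)'=-\Delta_sw_s$, and so $V\Delta_s^2$ is independent of $x$. Writing $Y=1/\sqrt V$, we obtain a functional equation of d'Alembert type,
\begin{equation}\label{fe}
G(s-x/2)-\eps G(s+x/2)=\sigma(s)Y(x),\qquad s\in\RR,\ x>\ell,
\end{equation}
where $\sigma$ is positive and continuous. As $x\downarrow\ell$ we have $Y(x)\to0$. For a gas the left side tends to $\int_{s-\ell/2}^{s+\ell/2}g$, and as $g>0$ this forces $\ell=0$. After convolving \eqref{fe} in $s$ with a smooth probability density of compact support, we may assume that $G$ and $\sigma$ are smooth.

For a chain, the left side of \eqref{fe} is annihilated by $\partial_s+2\partial_x$. Hence $Y'/Y$ is constant, and $V=\gamma e^{-\kappa x}$. Here $\kappa>0$ and $\ell=-\infty$ by \eqref{hyp}.

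For a gas, the left side is annihilated by $\partial_s^2-4\partial_x^2$. Hence $Y''/Y$ is constant. As $Y(0+)=0$ and $Y>0$ on $(0,\infty)$, the function $Y$ is a multiple of $x$, or of $\sinh\kappa x$ with $\kappa>0$.

In each case $V$ is one of the potentials \eqref{list}. This completes the proof of Theorem 1.

\step{5}

Suppose now that $V$ is not one of the potentials \eqref{list}. We show that there are many diffractive solutions, and then use \eqref{inter}.

By Theorem 1, $p_2^+\ne0$ for some solution released from rest. As $p^+$ is continuous and $U$ is strictly decreasing in $x$, there is an open interval $J\subset(0,\infty)$ such that, for each $a\in J$, this happens for some solution of energy $a^2$. Fix $a\in J$. The increasing triple with sum zero, energy $a^2$ and middle entry $m$ is
\[
\omega(m)=\Big(-\frac m2-\sqrt{a^2-\tfrac34m^2},\ \ m,\ \ -\frac m2+\sqrt{a^2-\tfrac34m^2}\Big).
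\]
The curve $U(x,y)=a^2$ is connected, being the graph of a continuous function on $(V^{-1}(a^2),\infty)$. It crosses the line $x=y$, and for the solution released from rest at that point $p_2\equiv0$ by symmetry. Hence some solution released from rest has $p^+=\omega(m)$, where $m\ne0$ is so small that the entries of $\omega(m)$ are distinct. Its incoming momenta $u=-\omega(m)$ satisfy
\[
u_1>u_2>u_3,\qquad u_2=-m .
\]

Let $(x_T,y_T,p_T)$ be the state of this solution at the time $-T$, where $T$ is a large integer. For $s\ge0$, consider the solution with initial state
\begin{equation}\label{fam}
(x_T+s,\ y_T,\ p_T).
\end{equation}
Its total momentum is zero. As $T\to\infty$ its energy tends to $a^2$, and by \eqref{close}, with time reversed, its incoming momenta tend to $u$, in both cases uniformly in $s$. For $s=0$ we have $p_2^+=m$. We claim that there are numbers $s(T)$ for which $p_2^+\to-m$.

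To see this, consider first any sequence of states with $x,y\to\infty$ and $p\to v$, where $v_1>v_2$ and $v_2<v_3$. We show that at suitable later times
\begin{equation}\label{swap}
x,y\to\infty,\qquad p\to(v_2,v_1,v_3).
\end{equation}
Let $2\delta=\min(v_1-v_2,v_3-v_2)$ and fix a large $R$. As long as $x\ge R$, $\dot x\le-\delta$ and $\dot y\ge\delta$, the momenta change by at most
\[
C\int\big(f(x)+f(y)\big)\,dt\le C\big(V(R)+V(y(0))\big)/\delta .
\]
For large $R$ this is too small to violate the two inequalities for the velocities. Hence $x$ decreases to $R$, while $y$ increases. From that moment, for a bounded time, the third particle decouples in the limit. The other two perform a two-body collision, at the end of which $x=R$ again and $p_1,p_2$ have been interchanged. Letting $R\to\infty$ sufficiently slowly along the sequence, we obtain \eqref{swap}. There is a mirror image of this statement, in which $v_1<v_2$ and $v_2>v_3$, and the last two momenta are interchanged.

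Return to \eqref{fam}. If $T$ is fixed and $s\to\infty$, the first particle decouples, and the other two collide and come back to the distance $y_T$ with their momenta interchanged. So if $s(T)$ grows fast enough, these solutions pass through a sequence of states with $x,y\to\infty$ and $p\to(u_1,u_3,u_2)$. By \eqref{swap} and its mirror image, they later pass through states with $x,y\to\infty$ and
\[
p\to(u_3,u_1,u_2),\qquad\hbox{and then}\qquad p\to(u_3,u_2,u_1).
\]
The last triple is increasing, so by \eqref{close} it is the limit of $p^+$. This proves the claim.

Now let $|m'|<|m|$. As $p^+$ is continuous in $s$, for each large $T$ there is an $s$ for which $p_2^+=m'$. In this way we obtain a sequence of solutions with $p^-\to u$ and $p^+\to\omega(m')$. We may add a common velocity $\nu$ to all three particles. If $K$ is an integral with limit $\Lambda$, it follows from \eqref{inter} that
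\begin{equation}\label{arc}
\Lambda\big(\nu\mathbf1+\omega(m')\big)=\Lambda(\nu\mathbf1+u),\qquad|m'|<|m|,\quad\nu\in\RR,
\end{equation}
where $\mathbf1=(1,1,1)$.

Suppose that $\Lambda$ is real analytic. By \eqref{arc} it is constant on an arc of the circle
\[
p_1+p_2+p_3=3\nu,\qquad|p-\nu\mathbf1|^2=2a^2,
\]
and hence on the whole circle. These circles, for $\nu\in\RR$ and $a\in J$, fill an open set. The derivative of $\Lambda$ along the rotations about the axis $\RR\mathbf1$ therefore vanishes identically, and $\Lambda$ depends only on $\sum p_n$ and $|p|^2$. As $K=\Lambda(p^+)$, part (a) of Theorem 2 follows.

Suppose instead that $\Lambda(p)=\varphi(p_1)+\varphi(p_2)+\varphi(p_3)$. Since \eqref{arc} holds for all $\nu$, it is also satisfied by every mollification $\psi$ of $\varphi$. Differentiating at $m'=0$, we find
\[
\psi'(\nu+a)+\psi'(\nu-a)=2\psi'(\nu),\qquad\nu\in\RR,\quad a\in J .
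\]
Differentiating in $a$, we see that every point of the interval $2J$ is a period of $\psi''$, and so $\psi''$ is constant. Hence $\varphi$, being a limit of such functions $\psi$, is a polynomial of degree at most two. By \eqref{inter}, $K_N=\sum\varphi(p_n^+)$ is then a linear combination of $N$, $\sum p_n$ and $H$, with coefficients independent of $N$. This proves part (b).

\medskip
\noindent{\bf Remark:} The limits $p^\pm$ also exist for repulsive potentials which are not integrable at infinity, and \eqref{nd} makes sense for them. Our proof does not cover this case. The factor $1-2^{2/\alpha-1-\alpha}$ in the remark in Step 3 vanishes at $\alpha=1$, which indicates that the Coulomb gas would require a finer computation. Potentials with an attractive part are also outside the scope of the two theorems.

\begin{thebibliography}{DLSTT}

\bibitem[BB]{BB} H.~W.~Braden and J.~G.~B.~Byatt-Smith, On a functional differential equation of determinantal type, Bull. London Math. Soc. 31 (1999), 463--470.

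\bibitem[BC]{BC} M.~Bruschi and F.~Calogero, General analytic solution of certain functional equations of addition type, SIAM J. Math. Anal. 21 (1990), 1019--1030.

\bibitem[BP]{BP} V.~M.~Buchstaber and A.~M.~Perelomov, On the functional equation related to the quantum three-body problem, Amer. Math. Soc. Transl. Ser. 2, 175 (1996), 15--34.

\bibitem[CRM]{CRM} F.~Calogero, O.~Ragnisco and C.~Marchioro, Exact solution of the classical and quantal one-dimensional many-body problems with the two-body potential $V_a(x)=g^2a^2/\sinh^2(ax)$, Lett. Nuovo Cimento 13 (1975), 383--387.

\bibitem[DLSTT]{DLSTT} P.~Deift, L.-C.~Li, H.~Spohn, C.~Tomei and T.~Trogdon, On the open Toda chain with external forcing, arXiv:2012.02244.

\bibitem[Fl]{Fl} H.~Flaschka, The Toda lattice. II. Existence of integrals, Phys. Rev. B 9 (1974), 1924--1925.

\bibitem[Ga]{Ga} G.~A.~Galperin, Asymptotic behaviour of particle motion under repulsive forces, Comm. Math. Phys. 84 (1982), 547--556.

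\bibitem[GZ]{GZ} G.~Gorni and G.~Zampieri, Complete integrability for Hamiltonian systems with a cone potential, J. Differential Equations 85 (1990), 302--337.

\bibitem[Gu]{Gu} B.~M.~Gurevich, Asymptotically additive integrals of motion for particles with nonpairwise interaction in dimension one, in: Dynamical Systems and Statistical Mechanics, Adv. Soviet Math. 3, Amer. Math. Soc., 1991.

\bibitem[GS]{GS} B.~M.~Gurevich and Yu.~M.~Suhov, Stationary solutions of the Bogoliubov hierarchy equations in classical statistical mechanics. 1, Comm. Math. Phys. 49 (1976), 63--96.

\bibitem[Hu]{Hu} A.~Hubacher, Classical scattering theory in one dimension, Comm. Math. Phys. 123 (1989), 353--375.

\bibitem[KS]{KS} N.~G.~Khimchenko and Ya.~G.~Sinai, On the description of classical reflectionless potentials, Rep. Math. Phys. 20 (1984), 53--63.

\bibitem[Ku]{Ku} P.~P.~Kulish, Factorization of the classical and the quantum $S$ matrix and conservation laws, Theoret. and Math. Phys. 26 (1976), 132--137.

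\bibitem[Ma]{Mar} C.~Marchioro, Solution of a three-body scattering problem in one dimension, J. Math. Phys. 11 (1970), 2193--2196.

\bibitem[Mo1]{Mo1} J.~Moser, Finitely many mass points on the line under the influence of an exponential potential -- an integrable system, Lecture Notes in Phys. 38, Springer, 1975, 467--497.

\bibitem[Mo2]{Mo2} J.~Moser, Three integrable Hamiltonian systems connected with isospectral deformations, Adv. Math. 16 (1975), 197--220.

\bibitem[MZ]{MZ} J.~Moser and E.~Zehnder, Notes on Dynamical Systems, Courant Lecture Notes 12, Amer. Math. Soc., 2005.

\bibitem[OOS]{OOS} H.~Ochiai, T.~Oshima and H.~Sekiguchi, Commuting families of symmetric differential operators, Proc. Japan Acad. Ser. A 70 (1994), 62--66.

\bibitem[PS]{PS} S.~I.~Pidkuiko and A.~M.~Stepin, Polynomial integrals of Hamiltonian systems, Soviet Math. Dokl. 19 (1978), 282--286.

\bibitem[Ru]{Ru} S.~N.~M.~Ruijsenaars, Action-angle maps and scattering theory for some finite-dimensional integrable systems. I. The pure soliton case, Comm. Math. Phys. 115 (1988), 127--165.

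\bibitem[Sp]{Sp} H.~Spohn, Hydrodynamic Scales of Integrable Many-Body Systems, World Scientific, 2024.

\bibitem[Su]{Su} B.~Sutherland, Beautiful Models, World Scientific, 2004.

\bibitem[To]{To} M.~Toda, Vibration of a chain with nonlinear interaction, J. Phys. Soc. Japan 22 (1967), 431--436.

\bibitem[Va]{Va} L.~N.~Vaserstein, On systems of particles with finite-range and/or repulsive interactions, Comm. Math. Phys. 69 (1979), 31--56.

\bibitem[Ya]{Ya} R.~Yamilov, Symmetries as integrability criteria for differential difference equations, J. Phys. A 39 (2006), R541--R623.

\end{thebibliography}

\end{document}
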